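\documentclass{amsart}
\usepackage{amsmath, amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\CP}{{\mathbb{CP}}}
\newcommand{\CPb}{\overline{\mathbb{CP}}{}^2}
\numberwithin{equation}{section}

\begin{document}
\title{Branched covers and exotic quotients of real algebraic surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
  We show that the quotient of a simply connected real algebraic
  surface by complex conjugation can be an exotic simply connected
  $4$-manifold, answering a question that goes back to Donaldson.
  The examples come from branched covers whose monodromy has two
  holomorphic models, with opposite orientations.  With its
  orientation reversed, every smooth surface in $\mathbb{CP}^3$ is
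  such a quotient.  An explicit real complete intersection of
  multidegree $(2,2,2,4)$ has an irreducible quotient homeomorphic to
  $63\,\mathbb{CP}^2\#15\,\overline{\mathbb{CP}}{}^2$, and one
  homeomorphism type can contain arbitrarily many distinct quotients.
\end{abstract}
\maketitle

\section{Introduction}
A \emph{real surface} is a smooth complex projective surface $X$ with
an antiholomorphic involution $c$.  The orbit space $X/c$ is a closed
smooth $4$-manifold, oriented by $X$.  It is simply connected if $X$
is simply connected and $c$ has a fixed point.  The basic example is
$\CP^2/c\cong S^4$ \cite{Ku,Ma}.  Donaldson showed that a K3 surface
with real points has a rational surface as its quotient \cite{Do}, and
the question whether this construction can produce exotic simply
connected manifolds goes back to the same article; see
\cite[Section~3.2]{DK} for a survey.

Call a $4$-manifold \emph{completely decomposable} if it is
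diffeomorphic to a connected sum of copies of $\CP^2$, $\CPb$ and
$S^2\times S^2$.  Finashin proved that simply connected quotients are
completely decomposable for rational and Enriques surfaces \cite{F3},
for many double planes \cite{F1}, and for the complete intersections
obtained by the method of small perturbation \cite{F2}.  The assertion
that this always happens is known as the CDQ conjecture \cite{F1}.
Finashin and Shustin found a topological exception: the quotient can
be spin with nonzero signature \cite{FS}.  To our knowledge the smooth
question has remained open.  No quotient was known to be homeomorphic,
but not diffeomorphic, to a completely decomposable manifold.  In
particular the conjecture was undecided for nonspin quotients, and it
was undecided for complete intersections.  The gauge-theoretic results
\cite{Ak,Wa} are vanishing theorems.  For recent work on quotients of
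locally symmetric surfaces see \cite{BSS,Sz}.

In Section~\ref{sec:A} we construct real surfaces from branched covers
of the plane and determine their quotients up to diffeomorphism.
Section~\ref{sec:B} gives equations for some of them and shows that
the quotients are exotic.  We write $-M$ for the manifold $M$ with its
orientation reversed.  The general result is the following.

\begin{thm}\label{thm:A}
  Let $M$ be a connected smooth projective surface with a finite map
  $M\to\CP^2$ that is unbranched outside finitely many tangent lines
  of a smooth conic.  Then there is a real surface $(X,c)$ with the
  following properties.
  \begin{enumerate}
  \item The involution $c$ has fixed points.
  \item The quotient $X/c$ is diffeomorphic to $-M$ as an oriented
    manifold.
  \item The groups $\pi_1(X)$ and $\pi_1(M)$ are isomorphic.
  \end{enumerate}
  In particular, $-M$ is the quotient of a simply connected real
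  surface whenever $M$ is a smooth surface in $\CP^3$, or a smooth
  complete intersection surface of multidegree $(m,\dots,m)$.
\end{thm}

When $M$ is an intersection of quadrics, the real surface can itself
be taken to be a complete intersection.  Let $n\geq4$, and choose
distinct complex numbers $a_j=\alpha_j+i\beta_j$, $1\leq j\leq n$,
such that $a_1,\dots,a_4$ do not lie on a circle or a line.  For
$\varepsilon\in\R$ consider the equations
\begin{equation}\label{eq:W}
  x_0x_3=x_1^2+x_2^2,\qquad
  y_j^2=x_3-2\alpha_jx_1-2\beta_jx_2+(|a_j|^2-\varepsilon)x_0
  \quad(1\leq j\leq n).
\end{equation}
The equations with $j\leq4$ express $x_0,\dots,x_3$ as real linear
combinations of $y_1^2,\dots,y_4^2$.  What remains is one quartic and
$n-4$ quadrics in $y_1,\dots,y_n$.  They define a surface
$W_\varepsilon\subset\CP^{n-1}$, on which $c$ denotes ordinary complex
conjugation.

\begin{thm}\label{thm:B}
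  For small $\varepsilon>0$ the surface $W_\varepsilon$ is a smooth
  complete intersection of multidegree $(2,\dots,2,4)$ with real
  points.  Its quotient $Y_n=W_\varepsilon/c$ is diffeomorphic to
  $-M_n$, where $M_n$ is a smooth intersection of $n-3$ quadrics in
  $\CP^{n-1}$.
\end{thm}

Thus $Y_6$ is the K3 surface with reversed orientation.  The later
members of the sequence answer the question above, and show that the
CDQ conjecture fails for nonspin quotients and for complete
intersections:

\begin{thm}\label{thm:C}
  Let $n\geq7$.
  \begin{enumerate}
  \item The manifold $Y_n$ is simply connected and irreducible, and
    $-Y_n$ has a nonzero Seiberg--Witten invariant.
  \item For no $k\geq0$ is $Y_n\#k\,\CP^2$ diffeomorphic to a
    connected sum of copies of $\pm\CP^2$, $S^2\times S^2$ and
    $\pm\mathrm{K3}$.
  \item If $n$ is odd, then $Y_n$ is homeomorphic to
    $b^+\CP^2\#b^-\CPb$, where
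    \[
      b^+=2^{n-5}(n^2-7n+16)-1,\qquad b^-=2^{n-5}(n^2-11n+32)-1.
    \]
  \end{enumerate}
  In particular, $Y_7$ is an exotic $63\,\CP^2\#15\,\CPb$.
\end{thm}

Varying the branching orders gives many smooth structures at once.

\begin{thm}\label{thm:D}
  For every $N$ there are $N$ simply connected real surfaces whose
  quotients are simply connected, irreducible, homeomorphic to each
  other, and pairwise nondiffeomorphic.
\end{thm}

The orientation matters in these statements.  Akbulut's conjecture
that the Seiberg--Witten invariants of $X/c$ vanish when $b^+>1$
\cite{Ak,DK} refers to the orientation induced by $X$, and our
examples do not contradict it.  They show that its analogue for the
other orientation is false.  We do not decide Rokhlin's conjecture
\cite{F1}, which concerns the special case of double planes.

\subsection{Attribution}
The method has parallels with the description of the Cartwright--Steger
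surface by Stipsicz and Szab\'o \cite{SS}.  They identify a smooth
branched cover by realizing its monodromy holomorphically, treat the
singular point of the branch curve through the invariants of a complex
reflection group, and lift complex conjugation to the cover.  Here one
cover is realized holomorphically in two ways, and the reflection
group is dihedral.

Several ingredients are classical.  The covers in
Section~\ref{ss:fermat} are of the kind studied by Hirzebruch
\cite{Hi}, and their relation to products of curves appears in work of
Terasoma \cite{Te}.  Conjugating one factor of a product is a familiar
way to reverse the orientation of a complex surface \cite{Ko2}; it
also underlies the dual product-quotient surfaces of Bauer and
Pignatelli \cite{BP}.  Lemma~\ref{lem:ball} is an instance of a trick
of Montesinos \cite{Mo}, and real singular points with smooth quotient
were studied by Finashin \cite{F4}.  The use of iterated cyclic covers
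in Theorem~\ref{thm:D} follows Salvetti \cite{Sa}.

\section{The smooth construction}\label{sec:A}

If an orientation-preserving involution of a $4$-manifold fixes a
surface, its quotient is smoothed by squaring the normal coordinate in
an invariant tubular neighborhood.  We use the standard properties of
this smoothing.  It is well defined up to diffeomorphism, it is
compatible with cutting along the boundary of an invariant domain, and
for a holomorphic involution it agrees with the complex quotient.

\subsection{Two involutions of the quadric}
Put $Q=\CP^1\times\CP^1$ and identify $\CP^2$ with the space of
unordered pairs of points of $\CP^1$.  The quotient map by the
exchange of the factors is
\[
  \pi\colon Q\longrightarrow\CP^2,\qquad
  \pi(z,\zeta)=[1:z+\zeta:z\zeta].
\]
It is a holomorphic double cover, branched along the conic
$\mathcal C$ of pairs $\{a,a\}$.  The tangent line of $\mathcal C$ at
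$\{a,a\}$ consists of the pairs that contain $a$.  After a projective
transformation we may assume that the lines in Theorem~\ref{thm:A} are
\[
  L_j=\{\ell_j=0\},\qquad \ell_j=(z-a_j)(\zeta-a_j),\qquad
  1\leq j\leq n,
\]
for distinct $a_1,\dots,a_n\in\C$.  Each $\ell_j$ is a linear form in
the coordinates of $\CP^2$, and any three of these forms are
independent.

Now define
\[
  \theta(z,w)=(z,\bar w),\qquad \kappa(z,w)=(\bar w,\bar z),\qquad
  \varphi=\pi\circ\theta .
\]
The diffeomorphism $\theta$ reverses the orientation of $Q$, and it
conjugates the antiholomorphic involution $\kappa$ to the exchange of
the factors.  Hence $\varphi$ identifies $Q/\kappa$ with $\CPb$, as is
well known \cite{Le}.  Although $\varphi$ is not holomorphic, the
preimage of a tangent line is a complex curve:
\begin{equation}\label{eq:grid}
  \varphi^{-1}(L_j)=\{z=a_j\}\cup\{w=\bar a_j\}.
\end{equation}
The only fixed point of $\kappa$ on this curve is its node
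$p_j=(a_j,\bar a_j)$.

\subsection{Pulling back the cover}
Let $f\colon M\to\CP^2$ be as in Theorem~\ref{thm:A}.  Choose local
coordinates at a point of $\CP^2$ in which the lines $L_j$ through
that point are coordinate axes.  Near any preimage of the point there
are then coordinates on $M$ in which
\begin{equation}\label{eq:local}
  f(u,v)=(u^e,v^{e'}),\qquad e,e'\geq1 .
\end{equation}
Indeed, a connected normal cover of a bidisc, unbranched off the axes,
is determined by a finite-index subgroup of $\Z^2$.  It is smooth
exactly when the subgroup is $e\Z\oplus e'\Z$
\cite[Section~III.5]{BHPV}.

We form two fiber products,
\[
  Z=\{(x,p)\in Q\times M\mid\varphi(x)=f(p)\},\qquad
  Z'=\{(x,p)\in Q\times M\mid\pi(x)=f(p)\}.
\]
The space $Z'$ is a projective surface, the double cover of $M$
branched along $f^{-1}(\mathcal C)$.  The space $Z$ carries the
involution $c(x,p)=(\kappa(x),p)$.  The homeomorphism
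$\Theta=\theta\times\mathrm{id}\colon Z\to Z'$ takes $c$ to the
covering involution of $Z'\to M$.  Let $S\subset Z$ be the finite set
of points over $p_1,\dots,p_n$; all of them are fixed by $c$.  Write
$\mu_e$ for the group of $e$th roots of unity.

\begin{prop}\label{prop:charts}
  The space $Z$ is a normal complex surface for which $Z\to Q$ is
  finite and holomorphic and $c$ is antiholomorphic.  Moreover:
  \begin{enumerate}
  \item The surfaces $Z\setminus S$ and $Z'\setminus\Theta(S)$ are
    smooth, and $\Theta$ is an orientation-reversing diffeomorphism
    between them.
  \item Near a point of $S$ the surface $Z$ is $\C^2/\mu_e$ for some
    $e\geq1$, where $\mu_e$ acts by scalars.  In this chart
    $c(u,v)=(\bar v,\bar u)$, and in suitable coordinates $(s,t)$ on
    $M$ the projection $Z\to M$ is
    \begin{equation}\label{eq:dihedral}
      (s,t)=(u^e+\bar v^e,\;u\bar v).
    \end{equation}
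  \end{enumerate}
\end{prop}

\begin{proof}
  We give a chart at each point $(x,p)\in Z$.

  Suppose first that $\kappa(x)\neq x$.  Then $\pi$ is a local
  biholomorphism at $\theta(x)$, so $Z'$ is locally isomorphic to $M$.
  Local coordinates $z,\zeta$ on the two factors of $Q$, centered at
  $\theta(x)$, serve as coordinates on $\CP^2$, and the lines through
  $f(p)$ are among the axes.  By \eqref{eq:local} there are
  coordinates $(u,v)$ on $Z'$ with $z=u^e$ and $\zeta=v^{e'}$.  We use
  $(u,\bar v)$ as a chart on $Z$.  The projection to $Q$ is
  holomorphic in this chart, because $w=\bar\zeta=\bar v^{e'}$.  The
  map $\Theta$ conjugates one coordinate, so it is a local
  diffeomorphism that reverses orientation.

  Suppose next that $\kappa(x)=x$ and that $x$ is none of the $p_j$.
  Then $f$ is unbranched over $\varphi(x)$.  Both $Z$ and $Z'$ project
  to $Q$ by local homeomorphisms, which we use as charts, and $\Theta$
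  becomes $\theta$.

  Finally let $x=p_j$, and translate so that $a_j=0$.  The functions
  $z+\zeta$ and $z\zeta$ are coordinates on $\CP^2$, and the only
  branch line nearby is $L_j=\{z\zeta=0\}$.  So $M$ has coordinates
  $(s,t)$ at $p$ with $s=z+\zeta$ and $t^e=z\zeta$, and locally
  \[
    Z=\{(z,w,t)\mid z\bar w=t^e\}.
  \]
  The map $(u,v)\mapsto(u^e,v^e,u\bar v)$ from $\C^2$ to this set is
  proper and surjective.  If $uv\neq0$, the points with the same image
  as $(u,v)$ are the $(\lambda u,\lambda'v)$ with
  $\lambda,\lambda'\in\mu_e$ and $\lambda\bar\lambda'=1$, that is,
  with $\lambda=\lambda'$.  If $uv=0$, they again form one scalar
  orbit.  This gives the chart $\C^2/\mu_e$, in which the projection
  to $Q$ is the holomorphic map $(u^e,v^e)$.  The involution
  $(z,w,t)\mapsto(\bar w,\bar z,t)$ is induced by
  $(u,v)\mapsto(\bar v,\bar u)$, and \eqref{eq:dihedral} follows from
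  $s=z+\bar w$.

  All these charts are normal, and each projects to $Q$ by a local
  biholomorphism away from the curves \eqref{eq:grid}.  The transition
  maps are therefore continuous and holomorphic outside a curve, so
  they are holomorphic.  The same argument shows that $c$, which
  covers $\kappa$, is antiholomorphic.
\end{proof}

In the variables $(u,\bar v)$, the two functions in
\eqref{eq:dihedral} are the basic invariants of the dihedral
reflection group of order $2e$.  This is how a singular point of $Z$
comes to lie over a smooth point of $M$.

Let $X\to Z$ be the resolution obtained at each point of $S$ by
blowing up the origin of $\C^2$ and then dividing by $\mu_e$.  It
replaces $\C^2/\mu_e$ by the total space of $\mathcal O_{\CP^1}(-e)$.
The surface $Z$ is finite over $Q$, so $Z$ and $X$ are projective.
The involution lifts to an antiholomorphic involution of $X$, still
denoted by $c$.  It fixes every point over a general fixed point of
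$\kappa$.

\subsection{The quotient near an exceptional curve}
The resolution turns out not to change the quotient.  The local
statement is the following.

\begin{lem}\label{lem:ball}
  Let $E$ be the disc bundle of an oriented Euclidean plane bundle
  over $S^2$.  Let $c$ be an orientation-preserving involution of $E$
  that covers a reflection of $S^2$ and maps fibers to fibers by
  linear isometries.  Then $E/c$ is diffeomorphic to the $4$-ball.
\end{lem}

\begin{proof}
  Regard the plane bundle as a Hermitian line bundle.  Since $c$
  reverses the orientation of the base, it is antilinear on the
  fibers.  Cut $S^2$ along a great circle perpendicular to the fixed
  circle.  Each half is invariant, and is equivariantly diffeomorphic
  to the unit disc $D^2\subset\C$ with complex conjugation.  Choose a
  $c$-fixed unit vector over the center of each half, and transport it
  radially with a $c$-invariant unitary connection.  This writes $E$
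  as the union of two copies of $D^2\times D^2$, on each of which $c$
  conjugates both coordinates.

  After rounding corners, each copy is a $4$-ball with the linear
  involution $\operatorname{diag}(1,1,-1,-1)$, whose quotient is a
  $4$-ball.  The two copies meet in a solid torus $S^1\times D^2$.  On
  it $c$ is the half-turn with two fixed arcs, whose quotient is a
  $3$-ball.  Thus $E/c$ is a boundary connected sum of two $4$-balls.
\end{proof}

\begin{thm}\label{thm:quotient}
  The oriented manifolds $X/c$ and $-M$ are diffeomorphic.
\end{thm}

\begin{proof}
  Around the image in $M$ of each point of $S$ take a small ball
  $\Delta=\{|s|^2+|t|^2\leq r^2\}$.  By \eqref{eq:dihedral}, its
  preimage in $\C^2$ is
  \[
    \{\,|u^e+\bar v^e|^2+|uv|^2\leq r^2\,\}.
  \]
  The two summands are homogeneous of positive degree and have no
  common zero except the origin.  Their sum therefore has positive
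  radial derivative away from the origin.  A radial diffeomorphism,
  equal to the identity near the origin, carries this set to a round
  ball and commutes with $\mu_e$ and $c$.

  It follows that the preimage $E_\Delta$ of $\Delta$ in $X$ is
  equivariantly diffeomorphic to the disc bundle of
  $\mathcal O_{\CP^1}(-e)$, with the involution induced by
  $(u,v)\mapsto(\bar v,\bar u)$.  This involution is antilinear and
  isometric on the fibers.  On the zero section it sends $u/v$ to
  $\bar v/\bar u$, which is the reflection in the unit circle.  By
  Lemma~\ref{lem:ball}, $E_\Delta/c$ is a $4$-ball.

  Outside the interiors of the $E_\Delta$,
  Proposition~\ref{prop:charts}(1) identifies $(X,c)$, reversing
  orientation, with the part of the holomorphic double cover $Z'\to M$
  that lies outside the interiors of the balls $\Delta$.  Hence $X/c$
  is obtained from $-M$ by removing finitely many $4$-balls and gluing
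  in $4$-balls.  Every diffeomorphism of $S^3$ extends over the
  $4$-ball \cite{Ce}, so the result is $-M$.
\end{proof}

\begin{rem}
  As a first test, let $f$ be the identity.  Then $e=1$, the surface
  $X$ is the blow-up of $Q$ at the real points $p_j$, and we recover
  the known fact that its quotient is still $\CPb$.
\end{rem}

\subsection{The fundamental group}

\begin{prop}\label{prop:pi1}
  The surface $X$ is connected, and $\pi_1(X)\cong\pi_1(M)$.
\end{prop}

\begin{proof}
  Passing from $Z$ to $X$ replaces cones on lens spaces by simply
  connected disc bundles.  By van Kampen's theorem it is enough to
  treat $Z$, or the homeomorphic space $Z'$.

  Let $R\subset Z'$ be the fixed curve of the covering involution
  $\tau$.  Every component of $Z'$ maps onto $M$, and a point of
  $f^{-1}(\mathcal C)$ has only one preimage.  So $Z'$ is connected.
  The curve $R$ is the preimage of the diagonal under the finite map
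  $Z'\to Q$.  It is therefore the support of a hyperplane section in
  some projective embedding, and it contains all singular points of
  $Z'$.  In this situation the Lefschetz theorem says that the pair
  $(Z',R)$ is $1$-connected \cite[Theorem~7.4]{Mi}.  Consequently the
  preimage $\widetilde R$ of $R$ in the universal cover of $Z'$ is
  connected.

  Let $\tilde\tau$ be a lift of $\tau$ that fixes a point of
  $\widetilde R$.  It then fixes all of $\widetilde R$.  A fixed point
  of any lift of $\tau$ lies in $\widetilde R$, so $\tilde\tau$ is the
  only lift with a fixed point.  In particular it commutes with the
  deck transformations, and $M$ is the quotient of the universal cover
  by $\pi_1(Z')\times\langle\tilde\tau\rangle$.  By Armstrong's
  theorem \cite{Ar}, the fundamental group of this orbit space is the
  acting group modulo the subgroup generated by the elements with
  fixed points.  That subgroup is $\langle\tilde\tau\rangle$, so
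  $\pi_1(M)\cong\pi_1(Z')$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}(1)--(3)]
  We observed that $c$ has fixed points when we constructed $X$.  The
  other two assertions are Theorem~\ref{thm:quotient} and
  Proposition~\ref{prop:pi1}.
\end{proof}

\section{The algebraic models}\label{sec:B}

\subsection{Covers of Fermat type}\label{ss:fermat}
Let $n\geq3$.  Choose integers $m_1,\dots,m_n\geq2$ with
$m_1=m_2=m_3=m$ and $m_j\mid m$ for all $j$.  Put
\[
  \widehat M=\{(\xi,\eta)\in\C^3\times\C^n\mid
      \eta_j^{m_j}=\ell_j(\xi),\ 1\leq j\leq n\}.
\]
The group $\C^*$ acts with weight $m$ on $\xi$ and weight $m/m_j$ on
$\eta_j$.  The coordinates $\eta_1,\eta_2,\eta_3$ have weight one and
vanish together only at the origin, so the action is free on
$\widehat M\setminus\{0\}$.  Let $M=M(m_1,\dots,m_n)$ be the quotient,
and let $f\colon M\to\CP^2$ be the map given by $[\xi]$.  A second
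finite map to $\CP^2$ is given by $[\eta_1:\eta_2:\eta_3]$.  We write
$h$ for the pullback of the hyperplane class by this second map; it is
ample.  Finally, set
\begin{equation}\label{eq:ABD}
  A=n-3-\sum_j\frac1{m_j},\qquad
  B=n-3-\sum_j\frac1{m_j^2},\qquad
  D=\frac1m\prod_jm_j .
\end{equation}

\begin{prop}\label{prop:fermat}
  The map $f\colon M\to\CP^2$ satisfies the hypotheses of
  Theorem~\ref{thm:A}.  The surface $M$ is simply connected, the class
  $h\in H^2(M;\Z)$ is primitive, and
  \[
    K_M=mA\,h,\qquad K_M^2=A^2D,\qquad 3\sigma(M)=-BD .
  \]
\end{prop}

\begin{proof}
  At a nonzero point of $\widehat M$ at most two of the $\eta_j$
  vanish, and the corresponding forms $\ell_j$ are independent.  So
  the $n$ equations have independent differentials there.  Thus $M$ is
  smooth, and $\widehat M$ is a complete intersection of dimension
  three that is smooth away from the origin.  The equations also show
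  that $f$ is finite and unbranched outside the lines $L_j$.

  By Hamm's theorem \cite{Ha}, the link of an isolated complete
  intersection singularity of dimension $d$ is $(d-2)$-connected.
  Hence $\widehat M\setminus\{0\}$ is connected and simply connected.
  It is a principal $\C^*$-bundle over $M$ with Euler class $\pm h$.
  The homotopy sequence of this bundle shows that $\pi_1(M)=1$ and
  that $h$ takes the value one on some element of $\pi_2(M)$.

  Write $\mathcal O(k)$ for the line bundle on $M$ with class $kh$.
  The Euler and normal sequences give an isomorphism of smooth complex
  bundles
  \[
    TM\oplus\mathcal O\oplus\mathcal O(m)^{\oplus n}\cong
    \mathcal O(m)^{\oplus3}\oplus\bigoplus_j\mathcal O(m/m_j).
  \]
  Therefore $c_1(M)=-mA\,h$ and $p_1(M)=-m^2B\,h^2$.  The second map
  to $\CP^2$ has degree $h^2=m_4\cdots m_n=D/m^2$, and the formulas
  follow from $p_1=3\sigma$.
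\end{proof}

\begin{proof}[Completion of the proof of Theorem~\ref{thm:A}]
  If all $m_j$ equal $m$, eliminating $\xi$ presents $M$ as a smooth
  intersection of $n-3$ hypersurfaces of degree $m$ in $\CP^{n-1}$.
  Any two smooth complete intersection surfaces of this multidegree
  are deformation equivalent, hence diffeomorphic as oriented
  manifolds.  The case $n=4$ gives the surfaces of degree $m\geq2$ in
  $\CP^3$, and the plane corresponds to $f=\mathrm{id}$.
\end{proof}

\subsection{The nodal complete intersection}
We now take all $m_j=2$, so that $M=M_n$, and turn to the surfaces
$W_\varepsilon$ of \eqref{eq:W}.  Write $g_j^\varepsilon(x)$ for the
linear form that is equated there with $y_j^2$.  Up to a nonzero
constant, the determinant of $g_1^\varepsilon,\dots,g_4^\varepsilon$
is that of the matrix with rows $(1,\alpha_j,\beta_j,|a_j|^2)$.  It is
nonzero because $a_1,\dots,a_4$ do not lie on a circle or a line.
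This justifies the elimination of $x$ in the Introduction.

Identify $Q$ with the quadric $x_0x_3=x_1^2+x_2^2$ by
\begin{equation}\label{eq:segre}
  x=\Bigl(z_0w_0,\ \frac{z_1w_0+z_0w_1}2,\
          \frac{z_1w_0-z_0w_1}{2i},\ z_1w_1\Bigr),
\end{equation}
where $z=z_1/z_0$ and $w=w_1/w_0$.  Then $\kappa$ is the conjugation
of the coordinates $x_k$, and on the chart $x_0=1$ we have
\begin{equation}\label{eq:circle}
  g_j^\varepsilon=(z-a_j)(w-\bar a_j)-\varepsilon
     =(x_1-\alpha_j)^2+(x_2-\beta_j)^2-\varepsilon .
\end{equation}
Sending $[y]$ to $[x]$ defines a finite map $W_\varepsilon\to Q$.

\begin{lem}\label{lem:nodes}
  For small $\varepsilon\neq0$ the complete intersection
  $W_\varepsilon$ is smooth.  The singular points of $W_0$ are the
  points over $p_1,\dots,p_n$, and they are real.  Near each of them
  the family and its involution have the form
  \begin{equation}\label{eq:milnor}
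    \nu_1^2+\nu_2^2+\nu_3^2=\varepsilon,\qquad
    c(\nu_1,\nu_2,\nu_3)=(\bar\nu_1,\bar\nu_2,-\bar\nu_3).
  \end{equation}
\end{lem}

\begin{proof}
  On the chart $y_k=1$, the surface $W_\varepsilon$ is obtained from
  the affine part $\{g_k^\varepsilon\neq0\}$ of $Q$ by adjoining
  square roots of the functions $g_j^\varepsilon/g_k^\varepsilon$,
  $j\neq k$.  It is smooth over any point at which the functions that
  vanish have independent differentials.

  For $\varepsilon=0$ the curves $\{g_j^0=0\}$ are those of
  \eqref{eq:grid}.  They meet each other transversally at smooth
  points, and no three have a common point.  These properties persist
  for small $\varepsilon$.  By \eqref{eq:circle} each curve is smooth
  when $\varepsilon\neq0$, and is singular only at $p_j$ when
  $\varepsilon=0$.

  Near a point over $p_j$ normalize $x_0=1$.  For $k\neq j$ we have
  $g_k^0(p_j)=|a_j-a_k|^2>0$.  So the point is real, and $y_k$ is
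  locally an analytic function of $(x_1,x_2,\varepsilon)$ with real
  coefficients.  The remaining equation becomes \eqref{eq:milnor} in
  the coordinates $\nu=(x_1-\alpha_j,\,x_2-\beta_j,\,iy_j)$.
\end{proof}

The quotient map of the nodal surface can be written down explicitly.

\begin{prop}\label{prop:explicit}
  The surface $W_0$ is equivariantly biholomorphic to the surface $Z$
  associated with $M_n\to\CP^2$.
\end{prop}

\begin{proof}
  Represent a point of $W_0$ by vectors $(z_0,z_1)$, $(w_0,w_1)$ and
  $y$ satisfying \eqref{eq:W} and \eqref{eq:segre}.  Put
  \[
    U_j=z_1-a_jz_0,\qquad V_j=\bar w_1-a_j\bar w_0 .
  \]
  Then $y_j^2=U_j\overline{V_j}$, whereas the value of $\ell_j$ at
  $\varphi(z,w)$ is $U_jV_j$.  Define
  \[
    \eta_j=y_j\,\frac{V_j}{|V_j|},
  \]
  with $\eta_j=0$ if $V_j=0$.  Since $|\eta_j|=|y_j|$, this function
  is continuous.  It satisfies $\eta_j^2=U_jV_j$, and changing the
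  representatives multiplies all $\eta_j$ by one common factor.  So
  $[\eta]$ is a well-defined point of $M_n$ over $\varphi(z,w)$, and
  we obtain a continuous map $W_0\to Z$ over $Q$.

  On each fiber this map multiplies the nonzero square roots by fixed
  nonzero numbers.  It is therefore bijective, and by compactness it
  is a homeomorphism.  Away from the curves \eqref{eq:grid} it is an
  isomorphism of unbranched covers.  Both surfaces are normal, so it
  is biholomorphic.

  Conjugation replaces $y_j$ by $\bar y_j$ and exchanges $U_j$ with
  $V_j$.  If $y_j\neq0$, then $\bar y_j=|U_j||V_j|/y_j$, and hence
  \[
    \bar y_j\,\frac{U_j}{|U_j|}=\frac{U_j|V_j|}{y_j}
      =\frac{y_j|V_j|}{\overline{V_j}}=\eta_j .
  \]
  If $y_j=0$, then $\eta_j$ vanishes before and after conjugation.
  Thus conjugation acts by $\kappa$ on $Q$ and fixes $[\eta]$, as
  required.
\end{proof}

\subsection{Smoothing the nodes}

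\begin{proof}[Proof of Theorem~\ref{thm:B}]
  Smoothness was proved in Lemma~\ref{lem:nodes}.  By
  \eqref{eq:circle}, every point of the real $(x_1,x_2)$-plane outside
  $n$ small discs lifts to real points of $W_\varepsilon$.

  Fix a small $\delta>0$.  Let $W_\varepsilon^\circ$ be obtained from
  $W_\varepsilon$ by deleting the sets $\{|\nu|<\delta\}$ in the
  coordinates \eqref{eq:milnor}.  For $0\leq\varepsilon\ll\delta^2$
  these compact manifolds with boundary form a smooth family.
  Ehresmann's theorem, applied with a $c$-invariant vector field,
  gives an equivariant diffeomorphism
  $W_\varepsilon^\circ\cong W_0^\circ$.

  By Proposition~\ref{prop:explicit}, the surface $X$ of
  Section~\ref{sec:A} is the minimal resolution of $W_0$.  In the
  chart $z-a_j=u^2$, $w-\bar a_j=v^2$, $y_j=uv$ we have
  $2|\nu|^2=(|u|^2+|v|^2)^2$.  So $X$ is the union of $W_0^\circ$ and
  disc bundles to which Lemma~\ref{lem:ball} applies.  Thus $X/c$ is
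  $W_0^\circ/c$ with its boundary components capped by $4$-balls.

  For $\varepsilon>0$ write $\nu=p+iq$ with $p,q\in\R^3$.  The closure
  of a deleted piece of $W_\varepsilon$ is
  \[
    |p|^2=\varepsilon+|q|^2,\qquad p\cdot q=0,\qquad
    2|q|^2\leq\delta^2-\varepsilon .
  \]
  The map $(p,q)\mapsto(p/|p|,q)$ identifies it with a disc bundle in
  $TS^2$.  With $\rho=\operatorname{diag}(1,1,-1)$, the involution is
  $(p,q)\mapsto(\rho p,-\rho q)$.  It preserves orientation, covers a
  reflection, and is a linear isometry on the fibers.  By
  Lemma~\ref{lem:ball}, $W_\varepsilon/c$ is also $W_0^\circ/c$ capped
  by $4$-balls.  Cerf's theorem \cite{Ce} and
  Theorem~\ref{thm:quotient} now give
  $W_\varepsilon/c\cong X/c\cong-M_n$.
\end{proof}

Proposition~\ref{prop:fermat} and the identity $K^2=2\chi+3\sigma$
give
\begin{equation}\label{eq:Mn}
  K_{M_n}=(n-6)h,\quad \sigma(M_n)=-2^{n-3}(n-4),\quad
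  \chi(M_n)=2^{n-4}(n^2-9n+24).
\end{equation}

\begin{rem}
  These numbers provide an independent check of Theorem~\ref{thm:B}.
  From its multidegree, $W_\varepsilon$ has Euler characteristic
  $2^{n-3}(n^2-5n+16)$ and signature $-2^{n-2}n$.  Its real locus $F$
  is glued from $2^{n-1}$ spheres with $n$ holes, so
  $\chi(F)=2^{n-1}(2-n)$.  Since $F\cdot F=-\chi(F)$, the formulas for
  a double branched cover give
  \begin{align*}
    \chi(Y_n)&=\tfrac12\bigl(\chi(W_\varepsilon)+\chi(F)\bigr)
              =2^{n-4}(n^2-9n+24),\\
    \sigma(Y_n)&=\tfrac12\bigl(\sigma(W_\varepsilon)-\chi(F)\bigr)
              =2^{n-3}(n-4).
  \end{align*}
  For $n=4$ the surface $W_0$ is a Kummer quartic with sixteen real
  nodes and $Y_4=S^2\times S^2$, in agreement with Donaldson's theorem
  on K3 surfaces.
\end{rem}

\subsection{Exotic quotients}
Let $M$ be a simply connected smooth projective surface with
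$b^+(M)>1$, given its complex orientation.  We use three known facts.
\begin{enumerate}
\item[(a)] The canonical class of $M$ has nonzero Seiberg--Witten
  invariant.  Consequently $M$ is not a connected sum of two manifolds
  that both have $b^+>0$ \cite{Wi}.
\item[(b)] If $M$ is minimal, then it is irreducible: in any smooth
  decomposition $M=M'\#M''$ one summand is a homotopy sphere
  \cite{Ko1}.
\item[(c)] If $M$ is minimal of general type, then its only basic
  classes are $\pm K_M$.  The divisibility of $K_M$ is therefore an
  invariant of the oriented smooth manifold \cite{Wi,FM}.
\end{enumerate}

\begin{proof}[Proof of Theorem~\ref{thm:C}]
  By Theorem~\ref{thm:B} we have $-Y_n\cong M_n$, which is simply
  connected.  Equation~\eqref{eq:Mn} shows that $b^\pm(Y_n)$ are the
  numbers $b^\pm$ in the statement, for every $n$.  In particular
  $b^+(M_n)=b^-(Y_n)$ equals $15$ for $n=7$ and is at least $63$ for
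  $n\geq8$.  For $n\geq7$ the class $K_{M_n}$ is ample, so $M_n$ is
  minimal.  Assertion (1) follows from (a) and (b).

  The manifold $-(Y_n\#k\,\CP^2)$ is a blow-up of $M_n$.  If it were a
  connected sum of the kind in (2), then by (a) a single summand would
  carry all of its $b^+$.  That number would be $1$, $3$ or $19$,
  which it is not.

  If $n$ is odd, then $w_2(M_n)$ is the reduction of the primitive
  class $h$, so it is nonzero.  The intersection form of $Y_n$ is thus
  odd and indefinite, hence diagonal.  Freedman's classification
  \cite{Fr} gives (3).
\end{proof}

\begin{rem}
  Mandelbaum and Moishezon proved that $M\#\CP^2$ is completely
  decomposable for every complete intersection surface $M$ \cite{MM}.
  Hence $Y_n\#\CPb$ is completely decomposable.  This manifold is the
  quotient of the blow-up of $W_\varepsilon$ at one pair of conjugate
  points.  So a single such blow-up makes the quotient standard, while
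  by Theorem~\ref{thm:C}(2) no number of $\CP^2$ summands does.
\end{rem}

\begin{proof}[Proof of Theorem~\ref{thm:D}]
  The appendix provides $N$ lists of branching orders with the same
  values of $A$, $B$ and $D$, but with different values
  $m=2^s$, $s=6,9,\dots,3N+3$.  Moreover $A$ is a positive integer and
  $B>0$.

  By Proposition~\ref{prop:fermat}, the corresponding surfaces $M$ are
  simply connected and have the same $K^2$ and the same negative
  signature.  Their canonical classes $2^sA\,h$ are ample and
  effective, so they are minimal of general type with $b^+>1$.  These
  classes are also even.  The intersection forms are therefore even,
  indefinite, and of equal rank and signature, and the surfaces are
  homeomorphic \cite{Fr}.

  The divisibilities $2^sA$ of the canonical classes are distinct.  By
  (c), there is no orientation-preserving diffeomorphism between two
  of the surfaces, and the signature excludes an orientation-reversing
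  one.  They are irreducible by (b).  Theorem~\ref{thm:A} realizes
  each $-M$ as the quotient of a simply connected real surface.
\end{proof}

\appendix

\section{The branching orders}
We construct the lists used in the proof of Theorem~\ref{thm:D}.  All
orders will be powers of two.  Encode a list by the polynomial
$P(T)=\sum_{k\geq1}n_kT^k$, where $n_k$ is the number of entries equal
to $2^k$.  Any polynomial of this form with nonnegative integer
coefficients, degree $s$ and leading coefficient at least three gives
a list as in Section~\ref{ss:fermat}, with $m=2^s$.  The quantities
\eqref{eq:ABD} become
\[
  A=P(1)-3-P(\tfrac12),\qquad B=P(1)-3-P(\tfrac14),\qquad
  \log_2D=P'(1)-s .
\]

For $s=6,9,\dots,3N+3$ put
\[
  G_s(T)=T^{s-2}+T^{s-3}+\dots+T^3+\gamma_sT^2+\gamma'_sT,
\]
where $\gamma_s,\gamma'_s$ are determined by $G_s(1)=0$ and
$G_s'(1)=s/3$.  These conditions prescribe integer values for
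$\gamma_s+\gamma'_s$ and $2\gamma_s+\gamma'_s$, so both numbers are
integers.  For a positive multiple $C$ of $16$, define
\[
  P_s(T)=(8T^2-6T+1)\,G_s(T)+C\,(T+T^2+T^3+T^4).
\]
This polynomial has no constant term.  The coefficient of $T^s$ is
$8$, that of $T^{s-1}$ is $2$, and that of $T^k$ is $3$ for
$5\leq k\leq s-2$.  Choose $C$ so large that the remaining four
coefficients are nonnegative for all $N$ values of $s$.

The factor $8T^2-6T+1$ vanishes at $\frac12$ and $\frac14$, and equals
$3$ at $T=1$.  Hence
\[
  P_s(1)=4C,\quad P_s(\tfrac12)=\tfrac{15}{16}C,\quad
  P_s(\tfrac14)=\tfrac{85}{256}C,\quad P_s'(1)=s+10C .
\]
For every $s$ we obtain
\[
  A=\tfrac{49}{16}C-3,\qquad B=\tfrac{939}{256}C-3,\qquad D=2^{10C},
\]
so $A$ is a positive integer and $B>0$, as required.

\end{document}
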